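# The heat current of a random-mass harmonic chain with pins and memory baths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the disorder-averaged heat current through a harmonic chain of $N$ random masses with finitely many pinned sites and two Langevin baths with memory. The mass law is any nondegenerate law with compact support in $(0,\infty)$, including two-point laws. For standard baths and $n\ge3$ macroscopically separated pins, the current has order $N^{-(n+1)/2}(\log N)^{n-3}$. This disproves the law $N^{-(n-1/2)}$ proposed by Roy and Dhar. We also find the exact constant in the Casher–Lebowitz $N^{-3/2}$ law, and for baths realizing any exponent above $1/2$.

## 1. Introduction

### The model

The masses $m_1,\dots,m_N$ are i.i.d. in a compact subset of $(0,\infty)$, with mean $1$ and variance $\sigma^2>0$. The potential energy is $\frac12\langle q,\Phi q\rangle$, where
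$$\langle q,\Phi q\rangle=\sum_{j=1}^{N-1}(q_{j+1}-q_j)^2+\sum_{i=0}^d\kappa_iq_{j_i}^2,\qquad 1=j_0<\dots<j_d=N .$$
The number $d\ge1$ and the stiffnesses are fixed, with $\kappa_i>0$ for $0<i<d$ and $\kappa_0,\kappa_d\ge0$. A *pin* is a site $j_i$ with $\kappa_i>0$. Put $N_1=j_1$ and $N_i=j_i-j_{i-1}$ for $i\ge2$. We assume $N_i\ge cN$ for all $i$. Equal spacing is allowed.

Sites $1$ and $N$ feel friction with memory kernels $K_L,K_R$, and the corresponding thermal noises at temperatures $T_L\ne T_R$. Each Laplace transform $\hat K(\zeta)$ is assumed analytic for $\operatorname{Re}\zeta>0$, bounded and continuous for $\operatorname{Re}\zeta\ge0$, real for real $\zeta$, and passive: $\operatorname{Re}\hat K\ge0$. We also assume that, for some $b_L,b_R\ge0$,
$$\gamma_{L,R}(\omega):=\operatorname{Re}\hat K_{L,R}(-i\omega)\asymp\omega^{b_{L,R}}\qquad(\omega\downarrow0).$$
White-noise baths and Rubin's baths have $b=0$. We call baths with $b=0$ *standard*.

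We use the usual formula for the stationary current [CL, D]:
$$J_N=\frac{T_L-T_R}{2\pi}\int_0^\infty\mathcal T_N\,d\omega,\qquad \mathcal T_N(\omega)=4\omega^2\gamma_L\gamma_R\,|(\mathsf H^{-1})_{1N}|^2,$$
$$\mathsf H=\Phi-\omega^2\operatorname{diag}(m_j)-i\omega\hat K_L(-i\omega)e_1e_1^T-i\omega\hat K_R(-i\omega)e_Ne_N^T .$$
Here $\mathcal T_N=0$ where $\gamma_L\gamma_R=0$. Write $\bar J_N=\mathbb EJ_N/(T_L-T_R)$.

### Previous results

For free ends and Rubin's baths, Verheggen [V] proved $\bar J_N\asymp N^{-1/2}$. Keller, Papanicolaou and Weilenmann [KPW] studied a continuum analogue.

For pinned ends and white-noise baths (the Casher–Lebowitz model [CL]), Ajanki and Huveneers [AH] proved $\bar J_N\asymp N^{-3/2}$. They assume that the masses have a density which is $C^1$ on its support, and they do not obtain a limiting constant. Dhar [D] predicted that the exponent depends on the memory kernel, and [AH] sketches an extension to his baths.

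Roy and Dhar [RD] proposed, on heuristic and numerical grounds, that $n\ge2$ pins give $N^{-(n-1/2)}$ and that one pin gives $N^{-3/2}$. I know of no rigorous determination of the order when there are interior pins.

### New results

For small $\omega$, give site $j_i$ the rate
$$\tau_i(\omega)=\frac{4\omega^2}{\kappa_i^2}\ \text{(interior pin)},\qquad \frac{4\omega^2\gamma(\omega)}{\kappa_i^2}\ \text{(pinned end)},\qquad \frac{4\gamma(\omega)}{(1+\gamma(\omega))^2}\ \text{(free end)},$$
where $\gamma$ is $\gamma_L$ or $\gamma_R$. Then $\tau_i\asymp\omega^{2a_i}$ for some $a_i\ge0$. Set
$$S=\sum_ia_i,\qquad a_*=\max_ia_i,\qquad n=\#\{i:a_i>0\}.$$

**Theorem 1.** As $N\to\infty$,
$$\bar J_N\asymp\begin{cases}(\log N/N)^{a_*+1/2},&S<2a_*,\\ N^{-(S+1)/2},&S=2a_*,\\ N^{-(S+1)/2}(\log N)^{n-3},&S>2a_*.\end{cases}$$

For standard baths, $n$ is the number of pins, and the theorem reads as follows.

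| Pins | Order of $\bar J_N$ | Prediction of [RD] |
|---|---|---|
| $0$ | $N^{-1/2}$ | $N^{-1/2}$ |
| $1$ | $N^{-3/2}(\log N)^{3/2}$ | $N^{-3/2}$ |
| $2$ | $N^{-3/2}$ | $N^{-3/2}$ |
| $n\ge3$ | $N^{-(n+1)/2}(\log N)^{n-3}$ | $N^{-(n-1/2)}$ |

**Theorem 2.** Suppose that $S\ge2a_*$, that $\gamma_{L,R}(\omega)/\omega^{b_{L,R}}$ converge as $\omega\downarrow0$, and that
$$N^{-1/2}\Big|\sum_i\mu_iN_i\Big|\to\infty\quad\text{for every }\mu\in\mathbb Z^d\setminus\{0\}.\tag{1}$$
Then $\bar J_N\sim\frac1{2\pi}\int_0^{N^{-1/3}}F_N(\omega)\,d\omega$, where
$$F_N(\omega)=\int_0^\infty\frac{2\pi v\tanh\pi v}{\cosh\pi v}\,e^{-(v^2+\frac14)\sigma^2N\omega^2/4}\prod_{i=0}^dP_{-\frac12+iv}\Big(\frac2{\tau_i(\omega)}-1\Big)dv$$
and $P_{-1/2+iv}$ is the Legendre function.

Condition (1) is automatic when there are no interior pins. It also holds if the ratios $N_i/N$ have rationally independent limits.

**Corollary 3.** (a) Suppose there are no interior pins and $\tau_0\sim\tau_1\sim c_0\omega^{2a}$ with $a>0$. Then
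$$\lim_{N\to\infty} N^{a+\frac12}\bar J_N=\frac{c_0\,\Gamma(a+\frac12)}{4\pi}\Big(\frac2\sigma\Big)^{2a+1}\int_0^\infty\frac{dv}{(v^2+\frac14)^{a+1/2}\cosh\pi v}.$$
The Casher–Lebowitz chain with friction force $-\gamma\dot q$ is the case $a=1$, $c_0=4\gamma$.

(b) Suppose there are $n\ge3$ pins of stiffness $\kappa$, including both ends, that $\gamma_L(0)=\gamma_R(0)=\gamma>0$, and that (1) holds. Then
$$\lim_{N\to\infty}\frac{N^{(n+1)/2}\bar J_N}{(\log N)^{n-3}}=\frac{\gamma\,\Gamma(\frac{n+1}2)}{4\pi^{n-1}\kappa^n}\Big(\frac8\sigma\Big)^{n+1}\int_0^\infty\frac{\sin^ny}{y^{n-2}}\,dy .$$

The integrable kernel $K(t)=\frac2\pi\int_0^\infty\omega^{b}e^{-\omega}\cos\omega t\,d\omega$ has $\gamma(\omega)=\omega^be^{-\omega}$. With free ends and $b>0$, part (a) gives $\bar J_N\sim CN^{-(1+b)/2}$. The choice $b=1$ gives Fourier scaling with an explicit conductivity.

All these results concern the disorder average. We make no claim about almost sure asymptotics.

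### Method

The starting idea is from Hannani, Phung, Tran and Trélat [HPTT], who treat an ordered chain. A memory kernel at one site acts on phonons through a Möbius function of its Laplace transform, so its rates can be designed by a cosine transform. In Section 2 we use this to replace each bath, and each pin, by one matrix in $G=SL_2(\mathbb R)$ with rate asymptotic to $\tau_i$.

If the disorder produced uniform phases between these matrices, Section 3 would give the answer. But the current is carried by resonances of polynomially small width, so weak convergence of the phases does not suffice. The main new ingredient is a local limit theorem at every polynomial scale (Proposition 7).

Its proof combines the Solovay–Kitaev commutator idea [DN] with a Nash argument in the style of Coulhon and Saloff-Coste [CS]. Kogler's local limit theorem [K] for finitely supported measures concerns a different regime and uses Diophantine assumptions. We need none.

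Constants $c,C>0$ are independent of $N$ and $\omega$. We write $\lambda=\log(1/\omega)$.

## 2. Each bath and each pin is one matrix

For $g\in G$, let $\|g\|$ be the operator norm and put
$$\rho(g)=2\log\|g\|,\qquad t(g)=\frac4{2+\|g\|_{HS}^2}=\frac2{1+\cosh\rho(g)}.$$
The function $t$ is Lipschitz in the matrix entries. It is *bi-invariant*, meaning invariant under left and right multiplication by rotations $R_\phi$. Multiplying $g$ on either side by $g'$ changes $t(g)$ by a factor between $\|g'\|^{-2}$ and $\|g'\|^2$.

Let $u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}$. For $k\in(0,\pi)$ and $\gamma_L\gamma_R>0$, define
$$A_j=u\Big(\frac{\omega^2m_j-2+2\cos k}{\sin k}\Big)R_k,\qquad B_i=u\Big(-\frac{\kappa_i}{\sin k}\Big)\quad(0<i<d).$$
For the left bath put $z_L=(1-\cos k-\kappa_0+i\omega\hat K_L(-i\omega))/\sin k$, and define $z_R$ in the same way. Set
$$B_0=\frac{R_{-k}}{\sqrt{\operatorname{Im}z_L}}\begin{pmatrix}1&0\\ \operatorname{Re}z_L&\operatorname{Im}z_L\end{pmatrix},\qquad B_d=\frac1{\sqrt{\operatorname{Im}z_R}}\begin{pmatrix}\operatorname{Im}z_R&0\\ \operatorname{Re}z_R&1\end{pmatrix}.$$
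Cut $A_N\cdots A_1=M_d\cdots M_1$ into independent products of lengths $N_i$. Then
$$\mathcal T_N=t(B_dM_dB_{d-1}\cdots B_1M_1B_0).\tag{2}$$

To prove (2), solve $q_{j+1}=\mathsf H_{jj}q_j-q_{j-1}$ with $q_0=0$ and $q_1=1$. Then $q_{N+1}=\det\mathsf H=1/(\mathsf H^{-1})_{1N}$. At step $j$, the vector $(q_j,(q_{j-1}-q_j\cos k)/\sin k)^T$ is multiplied by $R_ku((2\cos k-\mathsf H_{jj})/\sin k)$. If $g$ is the product in (2), this gives
$$\det\mathsf H=-\sin k\,\sqrt{\operatorname{Im}z_L\operatorname{Im}z_R}\ (i,1)\,g\,(1,i)^T .$$
Now use $\operatorname{Im}z=\omega\gamma/\sin k$ and $|(i,1)g(1,i)^T|^2=2+\|g\|_{HS}^2$.

For small $\omega$ we always choose $k$ so that $\omega=2\sin(k/2)$. A bath matrix has $t(B)=4\operatorname{Im}z/|z+i|^2$, the analogue of the absorption rate in [HPTT]. Direct substitution gives
$$t(B_i)\sim\tau_i,\qquad \rho_i:=\rho(B_i)=2a_i\lambda+O(1).$$

Put $\xi_j=m_j-1$, $\varepsilon=\omega^2/\sin k\sim\omega$, and $\Pi_l=A_l\cdots A_1$. Then
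$$R_{-lk}\Pi_l=\prod_{j=l}^1\big(I+\varepsilon\xi_jX(jk)\big),\qquad X(\phi)=\begin{pmatrix}\sin\phi\cos\phi&-\sin^2\phi\\ \cos^2\phi&-\sin\phi\cos\phi\end{pmatrix}.\tag{3}$$
This is a martingale in $l$. With $s=l\omega^2$ we have
$$\mathbb E\|\Pi_l\|^2\le2e^{Cs},\qquad \mathbb E\|R_{-lk}\Pi_l-I\|^{12}\le C_{s_0}s^6\quad(s\le s_0).\tag{4}$$
The first bound follows from orthogonality of the increments. The second follows from the Burkholder and Gronwall inequalities.

## 3. Uniform phases

Let $Z(y_1,\dots,y_m)=\mathbb E\,t(g_1\cdots g_m)$, where the $g_i$ are independent, have bi-invariant laws, and satisfy $\rho(g_i)=y_i$. Bi-invariant measures on $G$ commute, so $Z$ is symmetric. Hence
$$\text{appending an argument $y$, or changing one by $y$, changes $\log Z$ by at most $|y|$.}\tag{5}$$
Write $\boldsymbol\rho=(\rho_0,\dots,\rho_d)$ and $Z_\omega=Z(\boldsymbol\rho)$. Let $\beta=\max(S,2a_*)$. Let $\nu=n-3$ if $S>2a_*$, and $\nu=0$ otherwise.

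**Lemma 4.** For small $\omega$ we have $Z_\omega\asymp\omega^\beta\lambda^\nu$. Moreover, for $\mathbf y\in[0,\infty)^d$:

(a) If $S\ge2a_*$, then $Z(\boldsymbol\rho,\mathbf y)\le CZ_\omega e^{-\sum y_i/4}$.

(b) If $S\le2a_*$, then $Z(\boldsymbol\rho,\mathbf y)\le C\omega^{2a_*}$. If also $\sum y_i\le2(2a_*-S)\lambda$, then $Z(\boldsymbol\rho,\mathbf y)\ge c\omega^{2a_*}$.

*Proof.* Merging two arguments $y,y'$ replaces them by a random $Y\le y+y'$ with
$$\cosh Y=\cosh(y+y')\cos^2\phi+\cosh(y-y')\sin^2\phi,\qquad\phi\text{ uniform}.\tag{6}$$
Integration gives
$$Z(y,y')=\frac2{\cosh y+\cosh y'}\asymp e^{-\max(y,y')}.\tag{7}$$
Merging all arguments except the largest $\rho_i$ proves (b). It also proves the estimate of $Z_\omega$ when $S\le2a_*$.

By (6), $e^Y\ge\frac12e^{y+y'}(\cos^2\phi+e^{-2y'}\sin^2\phi)$. Integrating in $\phi$ gives
$$\mathbb Ee^{-Y/4}\le Ce^{-(y+y')/4},\qquad \mathbb Ee^{-Y/2}\le C(1+y')e^{-(y+y')/2},$$
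$$\mathbb E\min(e^{-Y},e^{-y''})\le Ce^{-(y+y'+y'')/2}.$$
The first bound and (7) give $Z(y_1,\dots,y_m)\le Ce^{-3y_1/4-(y_2+\dots+y_m)/4}$. Taking $y_1$ to be the largest $\rho_i$ proves (a) when $S=2a_*$. The other two bounds give, by induction on $m\ge3$,
$$Z(y_1,\dots,y_m)\le Ce^{-\sum y_i/2}\prod_{i\ge4}(1+y_i).$$
If $S>2a_*$, then $n\ge3$, and this yields $Z(\boldsymbol\rho,\mathbf y)\le C\omega^S\lambda^{n-3}e^{-\sum y_i/4}$.

It remains to bound $Z_\omega$ from below when $S>2a_*$. By (5) we may discard the bounded $\rho_i$ and label the rest $\rho_1,\dots,\rho_n$. Let $Y_j$ be the result of merging the first $j$ of them.

In (6), $\cosh Y$ has an arcsine law. So $Y$ has density at least $ce^{(Y-y-y')/2}$ on the part of $(|y-y'|,y+y')$ where $Y\ge1$.

Since $S>2a_*$, there is a strictly convex Euclidean polygon with sides $2a_1,\dots,2a_n$. Restrict $Y_2,\dots,Y_{n-2}$ to lie within $c\lambda$ of $\lambda$ times its successive diagonals from the initial vertex. Restrict $Y_{n-1}$ to $[\rho_n,\rho_n+1]$. For small $c$, all the required triangle inequalities hold.

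This region has volume at least $c\lambda^{n-3}$. The density bounds telescope to $ce^{(\rho_n-\rho_1-\dots-\rho_{n-1})/2}$, and $Z(Y_{n-1},\rho_n)\ge ce^{-\rho_n}$. Thus $Z_\omega\ge c\omega^S\lambda^{n-3}$. ∎

## 4. Short words reach every polynomial scale

Give $G$ the left-invariant Riemannian metric defined by $\|\cdot\|_{HS}$ on $\mathfrak{sl}_2$. Let $|g|$ be the distance from $g$ to $I$. Note that $|g'gg'^{-1}|\le\|g'\|^2|g|$.

Let $L$ be an integer with $\theta:=Lk\in[\omega^{1/10},1]$. Put
$$\delta=\varepsilon\theta,\qquad h=\delta\sqrt L,\qquad c_\theta=\operatorname{diag}(\theta^{-1/2},\theta^{1/2}).$$
Then $h^2\asymp\theta^2\delta$ and $\delta^2=o(h^3)$ as $\omega\to0$.

For a unitary representation $U$ of $G$ and a vector $f$, put $P=\mathbb EU(A_1)$ and
$$\mathcal E=\|f\|^2-\|P^Lf\|^2=\mathbb E\|U(\Pi_L)f-P^Lf\|^2,\qquad D(g)=\|U(c_\theta^{-1}gc_\theta)f-f\|.$$
We have $D(gg')\le D(g)+D(g')$ and $D(g^{-1})=D(g)$.

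**Lemma 5.** Fix $Q\ge1$. The following hold for small $\omega$, uniformly in $L$, $U$ and $f$.

(a) For each $g\in G$ there is $w$ with $|w^{-1}g|\le C\delta$ and $D(w)\le C(|g|/h+\lambda)\sqrt{\mathcal E}$.

(b) If $|g|\le h^2$, then $D(g)\le C\lambda\sqrt{\mathcal E}+\sup_{|g'|\le\omega^Q}D(g')$.

*Proof.* Call a scale $r$ *$(\eta,C)$-good* if, for every $Y$ in the unit ball of $\mathfrak{sl}_2$, some $w\in G$ satisfies
$$\|w-I-rY\|_{HS}\le\eta r,\qquad D(w)\le C\sqrt{\mathcal E}.$$

*Step 1. For each $\eta>0$ there is $C_\eta$ such that, for small $\omega$, every $r\in[C_\eta\delta,h]$ is $(\eta,C_\eta)$-good.*

Let $b=\lfloor r^2/\delta^2\rfloor\le L$. Resample independently the masses at the sites $\mathcal I=\{\lfloor iL/b\rfloor:1\le i\le b\}$. Primes denote the resampled configuration.

By (3), $W:=c_\theta R_{-Lk}\Pi_Lc_\theta^{-1}$ equals $\prod_{j=L}^1(I+\delta\xi_jX_\theta(j/L))$, where
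$$X_\theta(y)=\begin{pmatrix}\mathsf{sc}&-\mathsf s^2\\ \mathsf c^2&-\mathsf{sc}\end{pmatrix},\qquad\mathsf s=\frac{\sin\theta y}\theta,\quad\mathsf c=\cos\theta y .$$
Put $w=W^{-1}W'$. Then $D(w)=\|U(\Pi'_L)f-U(\Pi_L)f\|$. Since $\Pi_L$ and $\Pi_L'$ have the same law, $\mathbb ED(w)^2\le4\mathcal E$.

Expand $W'-W$ over subsets of sites. Only subsets meeting $\mathcal I$ contribute, and different subsets are orthogonal in $L^2$. Those of size at least two have total squared norm at most
$$Cb\delta^2\big((1+C\delta^2)^L-1\big)=O(r^2h^2).$$
Also $W=I+O_{L^2}(h)$. Hence, as $b\to\infty$ and $\omega\to0$,
$$\frac{w-I}r=\frac1{\sqrt b}\sum_{j\in\mathcal I}(\xi_j'-\xi_j)X_\theta(j/L)+o_{\mathbb P}(1).$$

For every $\theta\in[0,1]$, the functions $\mathsf s^2,\mathsf{sc},\mathsf c^2$ are linearly independent on $[0,1]$. At $\theta=0$ they are $y^2,y,1$. So along any sequence on which $\theta$ converges, $(w-I)/r$ tends in law to a nondegenerate Gaussian on $\mathfrak{sl}_2$.

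By compactness, the event $\|w-I-rY\|_{HS}\le\eta r$ has probability at least some $p_\eta>0$, uniformly for large $b$ and small $\omega$. Some outcome in this event has $D(w)^2\le4\mathcal E/p_\eta$.

*Step 2. Commutators.* Suppose $r,r'\le h\le\eta\le1$ and both $r,r'$ are $(\eta,C)$-good. If $w=I+r(Y+O(\eta))$ and $w'=I+r'(Y'+O(\eta))$, then
$$ww'w^{-1}w'^{-1}=I+[w-I,w'-I]\,w^{-1}w'^{-1}=I+rr'\big([Y,Y']+O(\eta)\big).$$
Each element of the unit ball of $\mathfrak{sl}_2$ is a sum of boundedly many brackets of elements of that ball. So $rr'$ is $(C_1\eta,C_1C)$-good, with $C_1$ absolute.

Start with $\eta$ small in terms of $Q$. Then all scales in $[(C_\eta\delta)^m,h^m]$, for $1\le m\le2Q+1$, are $(\frac1{10},C)$-good. For $m\ge2$ consecutive intervals overlap, because $\delta^2=o(h^3)$. Thus every scale in $[\omega^Q,h^2]\cup[C\delta,h]$ is $(\frac1{10},C)$-good.

*Step 3. Descent.* Let $r$ be such a scale. Every point of the ball of radius $r$ about $I$ is within distance $r/2$ of some $w$ with $D(w)\le C\sqrt{\mathcal E}$. Given $g$, apply this to $g$ itself if $|g|\le r$. Otherwise apply it to the point at distance $r$ on a minimal geodesic to $g$. We obtain
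$$|w^{-1}g|\le\max(|g|-r/2,\ r/2).$$
Replace $g$ by $w^{-1}g$ and repeat.

For (a), use $r=h$ at most $2|g|/h+1$ times, then halve $r$ repeatedly down to order $\delta$. For (b), halve from $h^2$ down to $\omega^Q$. Each halving phase has $O(\lambda)$ steps. ∎

## 5. A localization bound

**Lemma 6.** For all $\omega>0$ we have $\mathbb E\mathcal T_N(\omega)\le Ce^{-cN\min(\omega^2,1)}$. For small $\omega$ and all $l$, we have $\mathbb E\|\Pi_l\|^{-1}\le Ce^{-cl\omega^2}$.

*Proof.* We quantify Furstenberg's non-amenability argument. Let $U(g)f=f\circ g^{-1}$ act on functions on $\mathbb R^2\setminus\{0\}$ that are homogeneous of degree $-1$. This action is unitary for the normalized $L^2$ norm on the unit circle. For $f_0(v)=1/|v|$, Jensen's inequality gives
$$\langle U(g)f_0,f_0\rangle\ge(\|g\|_{HS}^2/2)^{-1/2}\ge\max\big(t(g),\|g\|^{-1}\big).\tag{8}$$
By (2) and independence, it suffices to prove $\|P^l\|\le Ce^{-cl\min(\omega^2,1)}$.

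Let $g_1=u(y_1)$ and $g_2=u(y_2)^T$ with $|y_1|,|y_2|\ge3$. Consider the cones $\mathcal C=\{|v_2|\le|v_1|\}$ and $\mathcal C'=\{|v_2|\ge|v_1|\}$. The maps $g_1^{\pm1}$ send $\mathcal C$ to disjoint cones in the interior of $\mathcal C'$. The maps $g_2^{\pm1}$ do the same with the roles reversed. These properties persist under small perturbations of $g_1,g_2$.

For a unit vector $f$, let $\mathsf m$ be the probability measure with density $|f|^2$ on the circle, and let $D_i=\|U(g_i)f-f\|$. Applying $g_i^{\pm1}$ changes the $\mathsf m$-measure of a cone by at most $2D_i$. So
$$\mathsf m(\mathcal C')\ge2\mathsf m(\mathcal C)-4D_1,\qquad \mathsf m(\mathcal C)\ge2\mathsf m(\mathcal C')-4D_2 .$$
Adding these gives
$$D_1+D_2\ge1/4.\tag{9}$$

For $\omega\le\omega_0$ with $\omega_0$ small, apply Lemma 5(a) with $L=\lfloor1/k\rfloor$ to $u(3)$ and $u(3)^T$. Then (9), for the vector $U(c_\theta)f$, gives $\mathcal E\ge ch^2$. Hence $\|P^L\|\le1-c\omega$, as required.

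For $\omega>\omega_0$, take $k=\pi/2$ and $\mathcal E=1-\|P^2f\|^2$. Put $f'=U(A_1)f$, and let $y_j=\omega^2(m_j'-m_j)$ with $m_j'$ an independent copy of $m_j$. Resampling $m_1$ or $m_2$ in $A_2A_1$ gives
$$\mathbb E\|U(u(y_1))f'-f'\|^2\le4\mathcal E,\qquad \mathbb E\|U(u(-y_2)^T)f'-f'\|^2\le4\mathcal E.$$
With probability bounded below, $|y_1|,|y_2|\ge c$. Taking bounded powers and using (9) yields $\mathcal E\ge c$, so $\|P^2\|\le1-c$. ∎

## 6. A local limit theorem

Fix $Q\ge1$, and let $U$ be the left regular representation on $L^2(G)$. Choose a smooth probability density $\chi$ supported in $\{|g|\le\omega^Q\}$, such that
$$\|\chi\|_2\le C\omega^{-3Q/2},\qquad \|U(g)\chi-\chi\|_2\le C\omega^{-5Q/2}|g| .$$
Cut $\Pi_l$ into four products of nearly equal length. Insert an independent $\chi$-distributed factor to the right of each. We call the result the *regularization* of $\Pi_l$, and denote its Haar density by $p_l$.

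Write $2X(\phi)=E_0+E_1\sin2\phi+E_2\cos2\phi$, and view $E_0,E_1,E_2$ as right-invariant vector fields. Let $W_s$ be the diffusion on $G$ started at $I$ with generator
$$\tfrac{\sigma^2}{16}(2E_0^2+E_1^2+E_2^2).$$
This operator is elliptic, so $W_s$ has a strictly positive density $\mathsf h_s(g)$, smooth in $(s,g)$ for $s>0$. Its law is invariant under conjugation by rotations.

If $\omega\to0$ and $l\omega^2\to s>0$, then
$$R_{-lk}\Pi_l\Rightarrow W_s.\tag{10}$$
Indeed, by the Lindeberg invariance principle, $\varepsilon\sum\xi_jX(jk)$ converges to a Brownian motion $\mathsf B$ in $\mathfrak{sl}_2$ with covariance $\frac{\sigma^2}{2\pi}\int_0^{2\pi}X\otimes X\,d\phi$. These martingales have bounded variances on bounded time intervals. So the solutions (3) of the linear equations they drive converge to the solution of $dW=d\mathsf B\,W$ [KP, Theorem 5.4]. Since $X^2=0$, there is no Itô correction.

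**Proposition 7.** Fix $c_1>0$ and $s_0\ge1$. Let $\omega$ be small, $l\omega\ge c_1$ and $s=l\omega^2\le s_0$. Put
$$V(g)=1+\frac{\|g\|-1}{\sqrt s},\qquad\Theta=\Big(1+\frac{\lambda^4}{l\omega}\Big)^9.$$

(a) For all $g$, $p_l(g)\le C\Theta s^{-3/2}V(g)^{-6}$.

(b) Uniformly for $s\in[1/s_0,s_0]$, $\ \sup_g\|g\|^5|p_l(R_{lk}g)-\mathsf h_s(g)|\to0$ as $\omega\to0$.

*Proof.* (a) Take $L=\lfloor\min(1/k,l/\lambda^4)\rfloor$, so that $\theta^{-9}\asymp\Theta$ and $\theta\ge c\lambda^{-4}$. The functions $f_j=P^j\chi$ are probability densities with nonincreasing $L^2$ norms. For $j\le l$, (4) gives
$$\|U(g)f_j-f_j\|_2\le\mathbb E\|U(\Pi_j^{-1}g\Pi_j)\chi-\chi\|_2\le C\omega^{-5Q/2}|g|.\tag{11}$$
We apply Lemma 5 to $f_j$, with $3Q+2$ in place of $Q$. By (11), the supremum in Lemma 5(b) is at most $\omega$.

For $r\le1$, consider the set
$$\Sigma_r=\{g:D(g)\le C(r/h+\lambda)\sqrt{\mathcal E}+\omega\}.$$
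By Lemma 5, it contains the $h^2$-balls about a set of points whose $C\delta$-balls cover the ball of radius $r$. Passing to a maximal $2h^2$-separated subset of these points gives
$$\operatorname{vol}\Sigma_r\ge cr^3(h^2/\delta)^3\ge c_2\theta^6r^3 .$$

Put $y=\|f_j\|_2^2$. The nonnegative function $\langle U(g)f_j,f_j\rangle$ has integral $1$, and conjugation preserves Haar measure. Hence $\operatorname{vol}\{D\le\sqrt y\}\le2/y$.

If $y\ge C\theta^{-6}$, choose $r\le1$ with $c_2\theta^6r^3=3/y$. Then $\Sigma_r$ is not contained in $\{D\le\sqrt y\}$. Therefore
$$\|f_j\|_2^2-\|f_{j+L}\|_2^2=\mathcal E\ge\frac{cy}{\lambda^2+h^{-2}(\theta^6y)^{-2/3}} .$$
Initially $y\le C\omega^{-3Q}$. Summing over $O(\lambda)$ dyadic levels shows that $y$ falls below any $y_*\ge C\theta^{-6}$ within
$$C\lambda^3+Ch^{-2}(\theta^6y_*)^{-2/3}$$
blocks of length $L$. Since $l/L\ge\lambda^4$ and $h^2l/L\asymp\theta^2s$, we obtain
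$$\|f_j\|_2^2\le C\Theta s^{-3/2}\qquad(j\ge l/10).\tag{12}$$

Write $p_l=p'*p''$, where each of $p',p''$ is a convolution of two such $f_j$. By Cauchy–Schwarz, $\|p'\|_\infty\le C\Theta s^{-3/2}$. We have $V(gg')\le CV(g)V(g')$, so (4) gives $\int V^{12}p'\le C$. The same bounds hold for $p''$. Hence
$$\|V^6p_l\|_\infty\le C\|V^6p'\|_2\|V^6p''\|_2\le C\Theta s^{-3/2}.$$

(b) Now $\theta\ge1/2$ and $h^2\asymp\delta\asymp\omega$. By (12) and telescoping, some $j\in[l/10,l/5]$ has $\mathcal E\le CL/l\le Ch^2$. An element of size $C\delta$ is a product of boundedly many elements of size at most $h^2$. So Lemma 5 gives
$$\|U(g)f_j-f_j\|_2\le C(|g|+h\lambda)\qquad(g\in G).$$
As in (11), this bound passes to all later indices up to $l$. Cauchy–Schwarz then gives
$$\|U(g)p_l-p_l\|_\infty\le C(|g|+h\lambda).$$

Since $h\lambda\to0$, the densities $p_l(R_{lk}\,\cdot)$ are asymptotically equicontinuous. Regularization does not affect the weak limit (10). So, along any sequence on which $s$ converges, they converge locally uniformly to $\mathsf h_s$. Part (a) bounds them, and hence $\mathsf h_s$, by $C\|g\|^{-6}$. This proves (b). ∎

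## 7. Proof of Theorem 1

Put $x=\omega\sqrt N$ and $\mathcal R_N=N^{-(1+\beta)/2}(\log N)^\nu$. We divide the frequencies into four ranges.

### Very low frequencies

We claim that, for small $c_1$,
$$\int_0^{c_1/N}\mathcal T_N\,d\omega\le CN^{-1-\beta}=o(\mathcal R_N).\tag{13}$$

Suppose first that there are $m\ge1$ pins. Then $(\Phi^{-1})_{jj}\le CN$. So the trace norm of $\Phi^{-1/2}(\mathsf H-\Phi)\Phi^{-1/2}$ is at most $CN(N\omega^2+\omega)\le\frac12$. It follows that $|\det\mathsf H|\ge\frac12\det\Phi$.

The matrix-tree theorem gives $\det\Phi\ge cN^{m-1}$: use all the pins, and delete one bond between each consecutive pair. Hence $\mathcal T_N\le C\omega^{2+b_L+b_R}N^{2-2m}$. Its integral is at most $CN^{-1-2S}$, and $2S\ge\beta$.

Suppose now that there are no pins. By symmetry assume $b_R\ge b_L$, so that $\beta=b_R$. The matrix
$$\mathsf Z(\zeta)=\Phi/\zeta+\zeta\operatorname{diag}(m_j)+\hat K_L(\zeta)e_1e_1^T+\hat K_R(\zeta)e_Ne_N^T$$
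has positive definite Hermitian part for $\operatorname{Re}\zeta>0$. So $\mathsf Y=(\mathsf Z^{-1})_{NN}$ is analytic there, with positive real part.

At $\zeta=-i\omega$ we have $\operatorname{Re}\mathsf Y\ge\gamma_L|(\mathsf Z^{-1})_{1N}|^2$, and hence $\mathcal T_N\le4\gamma_R\operatorname{Re}\mathsf Y$. The elementary inequality $q_N^2\le CN(\langle q,\Phi q\rangle+N^{-2}\sum q_j^2)$ gives $\mathsf Y(1/N)\le C$. The Poisson representation of positive harmonic functions now gives
$$\int_0^{1/N}\operatorname{Re}\mathsf Y(-i\omega)\,d\omega\le\frac{2\pi}N\mathsf Y(1/N)\le\frac CN .$$
This proves (13).

### High frequencies

For $\omega$ above a large constant, the recursion of Section 2 gives $|\det\mathsf H|\ge\omega^N$, so $\mathcal T_N\le C\omega^{2-2N}$. Together with Lemma 6, this shows that the range $x^2\ge C_2\log N$ contributes $o(\mathcal R_N)$ if $C_2$ is large.

At the remaining frequencies, $\lambda\asymp\log N$. Because $t$ is Lipschitz, (4) shows that regularizing boundedly many subproducts in (2) changes $\mathbb E\mathcal T_N$ by at most $C\omega^{Q-S}e^{Cx^2}$. Fix $Q$ so large that this is $O(N^{-2-\beta})$. We omit this negligible additive error below.

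Fix $x_1$ such that $N_i\omega^2\ge3$ for all $i$ whenever $x\ge x_1$.

### The range $c_1N^{-1/2}\le x\le x_1$

Regularize each $M_i$, and bound its density by the bi-invariant function in Proposition 7(a). The radial part of Haar measure is $C\sinh\rho\,d\rho$, so $\int V^{-6}\|g\|^2dg\le Cs$. By (5),
$$\mathbb E\mathcal T_N\le C(\Theta_N/x)^{d'}Z_\omega,\qquad\Theta_N=\Big(1+\frac{\log^4N}{N\omega}\Big)^9,\tag{14}$$
with $d'=d$.

If $a_0=0$, we can take $d'=d-1$ instead. Indeed, $B_0$ is then bounded, and removing $M_1B_0$ from (2) costs only the factor $\mathbb E\|M_1B_0\|^2\le C$. Since $S=a_0+a_d+d-1$, in either case $\beta-d'>-1$.

The factor $\Theta_N$ is bounded unless $x\le N^{-1/2}\log^4N$, and there it is at most a power of $\log N$. By Lemma 4, the frequencies in this range with $x\le\eta$ therefore contribute at most
$$C\mathcal R_N\big(\eta^{\beta-d'+1}+o(1)\big),\qquad 0<\eta\le x_1.\tag{15}$$

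### The range $x_1\le x\le(C_2\log N)^{1/2}$

Write $M_i=M_i'M_i''M_i'''$, where the outer factors have length $\lfloor\omega^{-2}\rfloor$. The middle factor has length at least $N_i/3$. Regularize the outer factors.

By Proposition 7, their densities lie between the bi-invariant functions $c\mathbf 1_{\|g\|\le2}$ and $C\|g\|^{-6}$. Hence (5) gives
$$\mathbb E\mathcal T_N\asymp\mathbb EZ(\boldsymbol\rho,\mathbf y),\qquad y_i=\rho(M_i'').\tag{16}$$

*Suppose $S\ge2a_*$.* Lemma 6 gives $\mathbb Ee^{-y_i/4}\le Ce^{-cx^2}$. By Lemma 4(a),
$$\mathbb E\mathcal T_N\le CZ_\omega e^{-cx^2}.\tag{17}$$
The integral of this bound is $O(\mathcal R_N)$. For $x\in[x_1,2x_1]$, (4) shows that $\sum y_i\le C$ with probability at least $\frac12$. There (5) and (16) give $\mathbb E\mathcal T_N\ge cZ_\omega$. Thus $\bar J_N\asymp\mathcal R_N$.

*Suppose $S<2a_*$.* Lemma 4(b) gives $\mathbb E\mathcal T_N\le C\omega^{2a_*}$ throughout the range. By (4), $\mathbb Ee^{\sum y_i}\le Ce^{Cx^2}$. So if $x^2\le c_3\log N$ with $c_3$ small, the event $\sum y_i\le2(2a_*-S)\lambda$ has probability at least $\frac12$. For these $x$, Lemma 4(b) gives $\mathbb E\mathcal T_N\ge c\omega^{2a_*}$. Integration yields $\bar J_N\asymp(\log N/N)^{a_*+1/2}$. ∎

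## 8. Exact asymptotics

Put $\varphi_v(\rho)=P_{-1/2+iv}(\cosh\rho)$ and $\mathsf w(v)=2\pi v\tanh(\pi v)/\cosh(\pi v)$. We use the following classical facts [H, L].

The function $\varphi_v$ is the spherical function of the hyperbolic plane with Laplace eigenvalue $-(v^2+\frac14)$. It is bounded by $1$, and its expectation is multiplicative over independent bi-invariant factors. The left side of (8) equals $\varphi_0(\rho(g))$. Mehler's formulas state that
$$\frac2{1+\cosh\rho}=\int_0^\infty\mathsf w(v)\varphi_v(\rho)\,dv,\qquad\varphi_v(\rho)=\frac1{\pi\sqrt2}\int_{-\rho}^\rho\frac{e^{ivy}\,dy}{\sqrt{\cosh\rho-\cosh y}}.\tag{18}$$

### Proof of Theorem 2

On bi-invariant functions, the generator of $W_s$ is $\sigma^2/4$ times the hyperbolic Laplacian. Hence
$$\mathbb E\varphi_v(\rho(W_s))=e^{-(v^2+1/4)\sigma^2s/4}.$$
Let $W^{(1)},\dots,W^{(d)}$ be independent copies of the diffusion at the times $s_i=N_i\omega^2$. By (18), (5) and $t(B_i)\sim\tau_i$,
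$$F_N(\omega)=(1+o(1))\,\mathbb EZ\big(\boldsymbol\rho,\rho(W^{(1)}),\dots,\rho(W^{(d)})\big),\tag{19}$$
uniformly for $\omega\le N^{-1/3}$. Lemma 4(a) and (8) then give $F_N\le CZ_\omega e^{-cx^2}$.

By this bound and (13), (15) and (17), it suffices to show, for each fixed $T>1$, that the integral of $\mathbb E\mathcal T_N-F_N$ over $x\in[1/T,T]$, with respect to $\omega$, is $o(\mathcal R_N)$.

The hypothesis on $\gamma_{L,R}$ implies that $\omega^{2a_0}B_0B_0^T$ and $\omega^{2a_d}B_d^TB_d$ have nonzero limits as $\omega\to0$. So does $\omega B_i$ for each interior pin. The singular value decomposition, or the polar decomposition when $a_i=0$, therefore gives
$$B_i=C_i\,\mathsf a_i\,C_i',\qquad\mathsf a_i=\operatorname{diag}(N^{a_i/2},N^{-a_i/2}).$$
Here $C_d$ and $C_0'$ are rotations, which do not affect $t$. The other $C_i,C_i'\in G$ converge uniformly on $[1/T,T]$ to continuous functions of $x$.

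Give continuous functions on $G$ the norm $\sup_g\|g\|^5|f(g)|$. Since $\int\|g\|^{-3}dg<\infty$, (5) shows that the multilinear form
$$(f_1,\dots,f_d)\mapsto\int t(\mathsf a_dg_d\mathsf a_{d-1}\cdots g_1\mathsf a_0)\prod_if_i(g_i)\,dg_i$$
has norm at most $CZ_{1/\sqrt N}$.

After regularizing each $M_i$, the expectation $\mathbb E\mathcal T_N$ is this form evaluated at the densities of $C_i'M_iC_{i-1}$. By Proposition 7(b), we may replace $M_i$ by $R_{kN_i}W^{(i)}$, at a cost $o(1)$ in norm. At the same cost we may replace the matrices $C_i,C_i'$ by their limits.

The resulting densities depend norm-continuously on $x$, on $s_i$ and on the angle $kN_i$, because $\mathsf h_s$ is continuous and is $O(\|g\|^{-6})$. Thus
$$\mathbb E\mathcal T_N=Z_{1/\sqrt N}\,\big[\Psi_N(x;kN_1,\dots,kN_d)+o(1)\big],$$
where $(\Psi_N)$ is bounded and equicontinuous on $[1/T,T]\times(\mathbb R/2\pi\mathbb Z)^d$.

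Recall that $x=2\sqrt N\sin(k/2)$. For $\mu\ne0$, integration by parts over any subinterval of $[1/T,T]$ gives
$$\int e^{ik\sum\mu_iN_i}\,dx=O\Big(\sqrt N\Big/\Big|\sum\mu_iN_i\Big|\Big),$$
which tends to $0$ by (1). By Weyl's criterion and the Arzelà–Ascoli theorem, we may replace the angles in $\int\Psi_N\,dx$ by independent uniform ones.

A uniform rotation times $W^{(i)}$ has a bi-invariant law. So by (19), the angular average of $Z_{1/\sqrt N}\Psi_N$ is $F_N+o(Z_{1/\sqrt N})$. ∎

### Proof of Corollary 3

The bound $F_N\le CZ_\omega e^{-cx^2}$ lets us work at fixed $x$ and then integrate.

Let $\psi(y)=(1-e^{-y})^{-1/2}$. The second formula in (18) reads
$$\pi e^{\rho/2}\varphi_v(\rho)=\int_{-\rho}^\rho e^{ivy}\psi(\rho-y)\psi(\rho+y)\,dy .$$
Put $\hat\psi(v)=\int_0^\infty(\psi(y)-1)e^{-ivy}dy$, a bounded function. As $\rho\to\infty$, uniformly in $v$,
$$\pi e^{\rho/2}\varphi_v(\rho)=\frac{2\sin v\rho}v+2\operatorname{Re}\big(e^{iv\rho}\hat\psi(v)\big)+o(1).\tag{20}$$

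(a) By the beta integral, the right side of (20) is $2\pi\operatorname{Re}(\mathbf c(v)e^{iv\rho})+o(1)$, where
$$\mathbf c(v)=\frac{\Gamma(iv)}{\sqrt\pi\,\Gamma(\frac12+iv)},\qquad|\mathbf c(v)|^2=\frac1{\pi v\tanh\pi v}.$$
We have $e^{-\rho_0}\sim e^{-\rho_1}\sim c_0\omega^{2a}/4$. The Riemann–Lebesgue lemma removes the oscillating terms and leaves
$$F_N\sim c_0\omega^{2a}\int_0^\infty\frac{e^{-(v^2+1/4)\sigma^2x^2/4}}{\cosh\pi v}\,dv .$$
Integration in $\omega$ proves (a).

(b) Here $\rho_i=\log N+O(1)$ and $\prod_ie^{-\rho_i/2}\sim\gamma(\omega/\kappa)^n$. Also $\mathsf w(v)\sim2\pi^2v^2$ as $v\to0$. Expand the product of the $n$ expressions (20).

For $n\ge4$, every term other than the product of sines contributes $o((\log N)^{n-3})$, because $|\sin(v\rho_i)/v|\le C\min(\log N,1/v)$. In the product of sines, substitute $v=y/\log N$ and use dominated convergence.

For $n=3$, the other terms tend to zero by the Riemann–Lebesgue lemma, since $|{\pm\rho_0}\pm\rho_1\pm\rho_2|\to\infty$. The product of sines is evaluated by the product-to-sum formula and Dirichlet's integral.

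In both cases,
$$F_N\sim\gamma\Big(\frac\omega\kappa\Big)^ne^{-\sigma^2x^2/16}\,2^{n+1}\pi^{2-n}(\log N)^{n-3}\int_0^\infty\frac{\sin^ny}{y^{n-2}}\,dy .$$
Integration in $\omega$ proves (b). ∎
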